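\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}

\begin{document}

\title[Rank distribution with prescribed degrees]{Exchangeable pairs and the rank distribution of sparse random matrices with prescribed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting rank distribution over $\F_p$ of a random zero-one matrix whose row and column sums are prescribed, bounded and at least three. Under an explicit condition on these sums, which is necessary apart from a boundary case, the corank and the cokernel have the same limits as for uniform matrices. Analogous theorems hold for adjacency matrices and sandpile groups of random graphs with prescribed degrees, and it follows that the adjacency matrices are invertible over $\mathbb{Q}$ with high probability. Such limit laws were known for regular graphs, by a moment computation that diverges once two different degrees are present. For completely arbitrary degrees and every field, we also show that a configuration model with $N$ half-edges has expected rank within $4\sqrt N+4$ of the bound given by matchings.
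\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper concerns the rank distribution of random matrices with a bounded number of nonzero entries in each row and column. Fix a prime $p$ and an integer $m\ge0$. For a uniform $n\times(n+m)$ matrix over $\F_p$, the law of $n$ minus the rank tends to the distribution $\mathcal{Q}_p$ with masses
\begin{equation}\label{Qp}
\mathcal{Q}_p(j)=\frac1{p^{j(m+j)}}\,\frac{\prod_{i>j}(1-p^{-i})}{\prod_{i=1}^{m+j}(1-p^{-i})},\qquad j\ge0 .
\end{equation}
Fulman and Goldstein \cite{FG} used Stein's method to find the rate of convergence for this ensemble and for several with symmetry, and they pointed to sparse matrices as a challenge. We show that their limit laws persist at the sparsest scale.

Let $\varphi(x)=\sum_k\pi_kx^k$ be the generating function of a probability distribution on $\{3,\dots,\Delta\}$. A sequence of lists of degrees \emph{has limit $\varphi$} if only values $k$ with $\pi_k>0$ occur, and the proportion of entries equal to $k$ tends to $\pi_k$. Write $\gcd\varphi$ for the greatest common divisor of these values. For two such generating functions with $\varphi'(1)=\psi'(1)$, put
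\begin{equation}\label{F}
F(t)=\varphi\Bigl(1-\frac{\psi'(1-t)}{\psi'(1)}\Bigr)+\psi(1-t)+t\psi'(1-t)-1 .
\end{equation}
Then $F(0)=F(1)=0$, and our hypothesis is that
\begin{equation}\label{cond}
F(t)<0\qquad\text{for }0<t<1 .
\end{equation}

\begin{theorem}\label{main}
Let $B_n$ be uniform among the $n\times(n+m)$ zero-one matrices with prescribed row sums having limit $\varphi$ and prescribed column sums having limit $\psi$. Assume \eqref{cond}. If $p$ divides neither $\gcd\varphi$ nor $\gcd\psi$, then the law of $n-\rank_{\F_p}B_n$ tends to $\mathcal{Q}_p$ in total variation. Moreover, with $\cok B_n=\Z^n/B_n\Z^{n+m}$, every finite abelian $p$-group $G$ satisfies
\begin{equation}\label{CL}
\lim_{n\to\infty}P(\cok B_n\otimes\Z_p\cong G)=\frac{\prod_{i>m}(1-p^{-i})}{|G|^m\,|\Aut G|}.
\end{equation}
In particular, $B_n$ has rank $n$ over $\mathbb{Q}$ with probability tending to one.
\end{theorem}

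Condition \eqref{cond} is nearly necessary. By \cite{BLS}, the largest matching of rows to columns has size $(1-\max F+o(1))n$. If $F$ is positive somewhere, the corank is therefore of order $n$ over every field. This happens, for example, when $\varphi=\psi=\frac45x^3+\frac15x^{15}$. Only the case where $F$ attains its maximum $0$ at an interior point is left undecided. On the other hand, \eqref{cond} holds whenever $\varphi''$ and $\psi''$ are log-concave.

Section~\ref{sym} gives the corresponding result for the adjacency matrix of a random graph with prescribed degrees. The limit is the symmetric law of \cite{FG} for odd $p$ and the zero diagonal law for $p=2$, and the matrix is invertible over $\mathbb{Q}$ with probability tending to one. Section~\ref{lap} determines the Sylow $p$-subgroup of the sandpile group for all large $p$, without assuming \eqref{cond}. We obtain no rates of convergence in these limit theorems. Section~\ref{all} drops every assumption on the degrees and the field, and determines the rank up to an error of square root order.

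The usual route to \eqref{CL} is to compute the expected number of surjections from the cokernel onto each group $G$. It is not available here. If degrees $k<k'$ both occur in a graph, then with probability at least $e^{-Cn}$ a set of linearly many vertices of degree $k$ is joined only to a set of $k/k'$ times as many vertices of degree $k'$. The corank is then linear, so the expected number of surjections onto $\F_p^t$ grows exponentially once $t$ is large. We compute instead the moments of the \emph{limit} of the cokernel, which these rare events do not affect. An exchangeable pair shows that the corank is tight. An entropy inequality then shows that all null vectors are equidistributed. Finally, a switching argument identifies the moments as the sizes of explicit groups of conservation laws.

Four lines of earlier work are closest. First, for independent entries, universality of the rank goes back to \cite{BKW,CRR,Co,KK}. Wood \cite{W1,W2} introduced the moment method for cokernels, and universality is now known down to the threshold $\log n/n$ for the density \cite{JLY,NW1}. Second, for regular graphs and digraphs, M\'esz\'aros \cite{Me} and Nguyen and Wood \cite{NW2} found the limiting cokernel distributions, and invertibility was proved there and by Huang \cite{Hu}. These proofs use expected numbers of null vectors, which stay bounded in the regular case. Third, for irregular degrees, the rank over an arbitrary field is known up to $o(n)$ from \cite{CEGHR}; see \cite{BLS2,HMZ} for symmetric matrices. The paper \cite{CGHLMR} gives a criterion for full rank when the numbers of rows and columns differ by order $n$, in which case the limit law is degenerate. The plan of first proving that null vectors are equidistributed, and only then counting them, comes from that paper. Fourth, exact results over $\mathbb{R}$ for sparse Erd\H{o}s--R\'enyi graphs and their cores are in \cite{FKSS,GKSS}.

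Section~\ref{prelim} sets up a common framework and states a general result on moments, Theorem~\ref{moments}. Sections~\ref{tight}--\ref{mom} prove it. Sections~\ref{rect}--\ref{lap} apply it to rectangular, adjacency and Laplacian matrices, and Section~\ref{all} can be read independently. Throughout, ``whp'' means with probability tending to one as $n\to\infty$, and constants may depend on $p$, $m$, $\varphi$ and $\psi$.

\section{Preliminaries}\label{prelim}

We treat two models together. The \emph{graph model} is a uniform simple graph on $n$ vertices whose prescribed degrees have limit $\varphi$. In this model we set $m=0$ and $\psi=\varphi$, and every vertex is both a \emph{variable} and a \emph{check}. The \emph{matrix model} is the bipartite graph of $B_n$, in which the rows are the variables and the columns are the checks.

Let $V$ be the vertex set, $N$ the sum of the degrees, and $\cN(S)$ the set of vertices with a neighbor in $S$. Put $\partial S=\cN(S)\setminus S$. For a function $f$ from $V$ to an abelian group, define
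\[
(Mf)(v)=\lambda_{\deg v}f(v)+\sum_{u\sim v}f(u),
\]
where the $\lambda_k$ are fixed integers, all zero in the matrix model. Let $X_n$ be the dimension of the kernel of $M$ on $\F_p^V$.

Each model is a configuration model, that is, a uniform matching or bipartite matching of the $N$ half-edges, conditioned to be simple. The conditioning event has probability bounded away from zero, so statements that hold whp can be proved in the configuration model. The \emph{type} of a vertex consists of its degree and the multiset of degrees of its neighbors. We use the following standard facts (see \cite{vdH}).
\begin{itemize}
\item The graph converges locally to the corresponding unimodular Galton--Watson tree. In particular, each type has a positive limiting frequency.
\item Whp, balls of fixed radius about a fixed number of random vertices are disjoint trees.
\item Whp, there are only $o(n)$ vertex-disjoint cycles.
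\end{itemize}

\begin{lemma}\label{standard}
\textup{(a)} For each $\eta>0$ there is $\varepsilon>0$ such that whp every set of $s\le\varepsilon n$ vertices spans at most $(1+\eta)s$ edges.

\textup{(b)} For each $\varepsilon>0$ there is $\delta>0$ such that whp at least $\delta n$ edges leave every set $S$ with $|S|,|V\setminus S|\ge\varepsilon n$. In the graph model, whp at least $\delta n$ edges must be removed to make the graph bipartite.
\end{lemma}

\begin{proof}
These are familiar first moment bounds. The expected number of $s$-sets violating (a) is at most $(Cn/s)^s(Cs/n)^{(1+\eta)s}$, and the sum over $s\le\varepsilon n$ tends to zero. For (b), let $h_2$ be the binary entropy function. Since all degrees are at least three, at most $\exp(Nh_2(x)/3+o(n))$ sets carry $xN$ half-edges. Each has at most $\delta n$ outgoing edges with probability at most $\exp(-Nh_2(x)/2+c_\delta N)$, where $c_\delta\to0$ as $\delta\to0$. Likewise, each of the at most $2^{N/3}$ bipartitions cuts all but $\delta n$ edges with probability at most $2^{-N/2+c_\delta N}$.
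\end{proof}

\begin{lemma}\label{small}
There is $\varepsilon_0>0$ with the following property. Let $R$ and $W$ be possibly empty sets, each consisting of a fixed number of random checks of prescribed degrees. Whp, every nonzero function $f$ from $V$ to an abelian group, such that $f=0$ on $W$ and $Mf=0$ outside $R\cup W\cup\cN(W)$, has support of size at least $\varepsilon_0n$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{standard}(a) with $\eta=1/(2\Delta+4)$, and take $\varepsilon_0=\varepsilon/(\Delta+1)$. Let $|S|<\varepsilon_0n$. Suppose $S$ spans $e_1$ edges and sends $e_2$ edges to vertices of $\partial S$ having at least two neighbors in $S$. Then $e_1+e_2\le(1+\eta)(|S|+e_2/2)$. The number of vertices of $\partial S$ with exactly one neighbor in $S$ is therefore at least
\[
3|S|-2e_1-e_2\ge|S|-\eta(2|S|+e_2)\ge|S|/2 .
\]
If $S$ is the support of $f$, then $Mf\ne0$ at all these vertices. So a counterexample has support of bounded size.

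Split this support into clusters by linking vertices at distance at most two. The restriction of $f$ to a cluster is again a counterexample, so assume there is one cluster. It lies within bounded distance of some $v\in R\cup W$, in a ball that is a tree and is far from the rest of $R\cup W$. Let $x$ be a vertex of the support farthest from $v$, and let $y$ be a neighbor of $x$ that is farther still. Then $(Mf)(y)=f(x)\ne0$. But $y\notin R\cup W\cup\cN(W)$, because $x\neq v$ when $v\in W$. This is a contradiction.
\end{proof}

For $S\subset V$, let $\tau(S)$ count the components $K$ of the subgraph induced on $S$ such that $K$ is a tree and the principal submatrix $M_K$ has a null vector over $\F_p$ with no zero coordinate. Our general hypothesis is the following.

\smallskip
\noindent\textbf{Condition (E).} For each $\varepsilon>0$ there is $\delta>0$ such that whp
$\tau(S)\le|\partial S|-\delta n$
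for all $S$ with $\varepsilon n\le|S|\le(1-\varepsilon)n$. In the matrix model, $S$ is required to lie in one side, which may be either side.
\smallskip

Let $G$ be a finite abelian $p$-group. For a set $R$ of checks, define
\[
\cS_R=\{f:V\to G\ :\ f\text{ is supported on variables, and }Mf=0\text{ outside }R\}.
\]
An integer linear system whose solution space over $\F_p$ has dimension $d$ has at most $|G|^d$ solutions in $G$, as one sees from a composition series. Hence
\begin{equation}\label{SR}
|\cS_R|\le|G|^{|R|}|\cS_\emptyset|\le|G|^{|R|+X_n}.
\end{equation}
Call $f$ \emph{generic} if its values on the variables do not lie in a coset of a proper subgroup.

The \emph{label} of an ordered pair $(v,u)$ of adjacent vertices is $(f(v),f(u))$. In the matrix model the label also records the side of $u$. If $v$ has ordered neighbors $u_1,\dots,u_k$, its \emph{pattern} is
\[
(a;b_1,\dots,b_k)=(f(v);f(u_1),\dots,f(u_k)).
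\]
In labels and patterns, entries belonging to variables range over $G$ and the others are zero. A pattern is \emph{valid} if $\lambda_ka+\sum_jb_j=0$.

A \emph{conservation law} is a function $\omega$ from labels to $\mathbb{R}/\Z$ that vanishes on zero labels, changes sign when the pair is reversed, and satisfies $\sum_j\omega(a,b_j)=0$ for every valid pattern at every vertex. Let $\Gamma(G)$ be the group of conservation laws.

\begin{lemma}\label{laws}
In the graph model, the conservation laws are the functions
\[
\omega(a,b)=\beta(a,b)+\chi(b)-\chi(a),
\]
where $\chi$ is a homomorphism, $\beta$ is bilinear, $\beta(a,b)=-\beta(b,a)$, and
\begin{equation}\label{lawcond}
\lambda_k\beta(a,a)+(k+\lambda_k)\chi(a)=0
\end{equation}
for all $a$ and all degrees $k$. In the matrix model they are the functions $\chi(b)-\chi(a)$ with $(\gcd\varphi)\chi=0$. If $\omega\ne0$, then $\sum_j\omega(a,b_j)$ is nonconstant on the set of all patterns at any given check.
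\end{lemma}

\begin{proof}
Since $k\ge3$, for any $b,b'$ a check has valid patterns $(a;b,b',b_3,\dots)$ and $(a;b+b',0,b_3,\dots)$ with the same remaining entries. So $b\mapsto\omega(a,b)-\omega(a,0)$ is a homomorphism. Put $\chi(b)=\omega(0,b)$, so that $\omega(a,0)=-\chi(a)$. In the matrix model this determines $\omega$, and the condition at a row of degree $k$ is $k\chi=0$. In the graph model, $\beta(a,b)=\omega(a,b)-\chi(b)+\chi(a)$ is additive in $b$ and antisymmetric, and the condition on valid patterns becomes \eqref{lawcond}. Finally, if the sum vanishes on all patterns, then the patterns $(0;b,0,\dots,0)$ give $\chi=0$, and the patterns $(a;b,0,\dots,0)$ give $\beta=0$.
\end{proof}

\begin{theorem}\label{moments}
Assume \textup{(E)}. Then $X_n$ is tight. If $Y_n$ is the number of generic elements of $\cS_\emptyset$, then every subsequential limit in distribution $Y$ of $Y_n$ satisfies
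\[
EY=|\Gamma(G)|\,|G|^{-m}.
\]
\end{theorem}

Condition (E) is in force in Sections~\ref{tight}--\ref{mom}.

\section{Tightness of the corank}\label{tight}

The main result of this section is a tail bound.

\begin{prop}\label{tails}
For every $\varepsilon>0$ there is $C$ such that $\limsup_nP(X_n\ge j)\le C\varepsilon^j$ for all $j$.
\end{prop}

We begin with a first moment bound for many null vectors at once. Let $Q=p^t$, and let $f:V\to\F_p^t$ have support $S$. Call $f$ \emph{spread} if at most $20pn^2/Q$ ordered pairs of vertices in $S$ have proportional values. Let $T$ be the set of edges whose ends have nonzero proportional values. An edge $vu$ is \emph{loose at $v$} if $f(u)\notin\F_pf(v)$. Let $L$ be the set of vertices at which some edge is loose.

\begin{lemma}\label{union}
For each $\delta>0$ there is $t$ such that whp
\[
|T|+|L|\le|S|+\delta n
\]
for every spread $f:V\to\F_p^t$ for which $Mf$ is nonzero at no more than $\sqrt n$ vertices.
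\end{lemma}

\begin{proof}
If $v\in L$ and $(Mf)(v)=0$, then reducing this equation modulo $\F_pf(v)$ shows that at least two edges are loose at $v$. An edge is loose at no more than two vertices. By Hall's theorem these vertices can therefore be assigned distinct loose edges. Direct each such edge away from the vertex to which it is assigned. The directed cycles are vertex-disjoint, so whp they can be destroyed by discarding $o(n)$ edges. A counterexample thus yields an acyclic set $T'$ of directed edges, disjoint from $T$, whose tails are distinct and satisfy $(Mf)(v)=0$, and such that
\[
r:=|T|+|T'|\ge|S|+\delta n/2 .
\]

Fix $f$ and $r$. We count the matchings of half-edges that admit such a structure. Direct the edges of $T$ arbitrarily. There are at most $5^N$ ways to specify which half-edges are tails and heads in $T$ and in $T'$, and at most $(N-2r-1)!!$ ways to match the others. All heads lie at vertices of $S$. Let $r_\ell$ be the number of heads at which the value of $f$ spans the line $\ell$.

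Each tail in $T$ must be matched to a head with the same line. After matching these, process the tails of $T'$, always taking the first one whose vertex has all its other half-edges matched. Acyclicity guarantees that there is one. The equation at that vertex determines the value of $f$ at the head. So the number of completions is at most
\[
\prod_\ell r_\ell!\le\prod_\ell r_\ell^{\,r_\ell}\le\Bigl(\frac1r\sum_\ell r_\ell^2\Bigr)^r\le\Bigl(\frac{20p\Delta^2n^2}{Qr}\Bigr)^r\le C^N\Bigl(\frac NQ\Bigr)^r .
\]
Here we used the weighted arithmetic-geometric mean inequality, the spread property, and $(N/r)^r\le e^N$. The constant $C$ does not depend on $t$.

Since $(N-1)!!/(N-2r-1)!!\ge(N/2e)^r$, a uniform matching admits the structure with probability at most $C_1^NQ^{-r}$. The same holds for a uniform bipartite matching, since these form a fraction at least $2^{-N/2}$ of all matchings. There are at most $Q^{|S|}$ functions with support $S$. Summing over $S$, $f$ and $r$ gives at most $C_2^NQ^{-\delta n/2}$, which tends to zero when $t$ is large.
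\end{proof}

Call a subspace $Z\subset\F_p^V$ \emph{eligible} if there is a set of at most $\sqrt n$ vertices outside which $Mf=0$ for all $f\in Z$, and every nonzero $f\in Z$ has support of size at least $\varepsilon_0n$. In the matrix model we also require that $Z$ be supported on one side. Subspaces of eligible spaces are eligible.

\begin{lemma}\label{rich}
For each $\varepsilon>0$ there is $d_0$ such that whp every eligible $Z$ of dimension at least $d_0$ has the following properties.
\begin{enumerate}
\item The functional $f\mapsto f(v)$ is nonzero on $Z$ for all but $\varepsilon n$ vertices $v$ (of the relevant side, in the matrix model).
\item In the graph model, $f\mapsto(f(u),f(v))$ maps $Z$ onto $\F_p^2$ for all but $\varepsilon n$ edges $uv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon_1=\min(\varepsilon_0,\varepsilon/(10\Delta))$, and let $\delta_1$ be given by (E) for $\varepsilon_1$. Take $t$ from Lemma~\ref{union} for $\delta=\min(\varepsilon_1,\delta_1/2)$, and put $d_0=2Q+1$.

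If more than $n/Q$ coordinate functionals on $Z$ are nonzero and mutually proportional, pass to their common kernel, and repeat. Each step shrinks the support by more than $n/Q$. We therefore stop at a nonzero subspace in which each class of proportional nonzero coordinates has size at most $n/Q$. Choose $t$ independent uniform vectors from this subspace, and regard them as $f:V\to\F_p^t$. Two linearly independent coordinates receive proportional values with probability at most $p/Q$. So the expected number of proportional pairs is at most $5pn^2/Q$, and with positive probability $f$ is nonzero and spread. Fix such an $f$. Then $|S|\ge\varepsilon_0n$.

A component $K$ of the graph $(S,T)$ contributes to $|S|-|T|-|L\cap S|$ a positive amount only if it is a tree containing no vertex of $L$, and it then contributes $1$. Such a $K$ is a component of the subgraph induced on $S$, and the values of $f$ on it lie on one line. It is counted by $\tau(S)$ unless $Mf\ne0$ somewhere on $K$. As $\partial S\subset L$, we obtain
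\[
-\delta n\le|S|-|T|-|L|\le\tau(S)+\sqrt n-|\partial S| .
\]
By (E), $|S|>(1-\varepsilon_1)n$, which proves (1).

In the graph model, each vertex of $S\setminus L$ with no neighbor outside $S$ meets at least three edges of $T$. Hence
\[
2|T|\ge3(|S|-|L|-\Delta\varepsilon_1n)\ge3(|T|-\delta n-\Delta\varepsilon_1n),
\]
so $|T|\le3(\delta+\Delta\varepsilon_1)n$. The map in (2) is onto for each edge inside $S$ that is not in $T$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tails}]
Choose two independent uniform directed edges $(a,b)$ and $(d,c)$, directed from rows to columns in the matrix model. Replace them by $(a,c)$ and $(d,b)$ if the four vertices are distinct and the result is simple, and otherwise do nothing. The second case has probability $O(1/n)$. If $X_n'$ is the new corank, then $(X_n,X_n')$ is an exchangeable pair.

The switch adds $xy^{\top}+yx^{\top}$ to $M$, where $x=e_a-e_d$ and $y=e_c-e_b$. Thus $|X_n'-X_n|\le2$. Suppose $x$ and $y$ are linearly independent as functionals on $\ker M$. A new null vector $f$ satisfies $Mf=-(y\cdot f)x-(x\cdot f)y$, and pairing with $\ker M$ gives $x\cdot f=y\cdot f=0$. In this case $X_n'=X_n-2$.

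By Lemma~\ref{small}, whp we may apply Lemma~\ref{rich} to the null vectors that vanish at $a$ and $b$. We use part (2) at the edge $dc$ in the graph model, and part (1) on each side in the matrix model. Consequently, for each $\varepsilon>0$ there are $d_1$ and an event $\mathcal{G}$ of probability $1-o(1)$ such that, given any graph in $\mathcal{G}$ with $X_n\ge d_1$, we have $X_n'=X_n-2$ with probability at least $1-\varepsilon$.

Exchangeability gives $P(X_n\ge i>X_n')=P(X_n'\ge i>X_n)$. For $i\ge d_1+2$, this implies
\[
(1-\varepsilon)P(X_n\in\{i,i+1\},\mathcal{G})\le\varepsilon P(X_n\in\{i-2,i-1\})+P(X_n\in\{i-2,i-1\},\mathcal{G}^c).
\]
Summing over $i=j,j+2,\dots$ yields $(1-\varepsilon)P(X_n\ge j)\le\varepsilon P(X_n\ge j-2)+2P(\mathcal{G}^c)$. Since $\varepsilon$ is arbitrary, the result follows.
\end{proof}

\section{Equidistribution of null vectors}\label{equi}

Lemma~\ref{rich} concerns spaces of large dimension. We now deduce a statement about every individual solution. Fix $G$, and let $R$ consist of a fixed number of random checks of prescribed degrees. Patterns are read with a uniformly random ordering of the neighbors.

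\begin{prop}\label{uniform}
For each $\eta>0$, whp every generic $f\in\cS_R$ has the following property. The pattern at a random vertex of any given degree and side is within $\eta$ in total variation of a uniform valid pattern. The label of a random edge is within $\eta$ of uniform.
\end{prop}

A \emph{test of dimension one} is the set of variables of a given type. In the graph model, a \emph{test of dimension two} is the set of directed edges whose ends have given degrees $(k,k')$. Whp every test has size of order $n$.

The \emph{profile} of $f$ lists the law of its value or label at a random member of each test, and the law of its pattern at a random check of each degree. Profiles lie in a compact set that does not depend on $n$. A point of this set is \emph{persistent} if every neighborhood $O$ of it satisfies
\[
\limsup_nP(\text{some }f\in\cS_R\text{ has profile in }O)>0 .
\]
By compactness, whp all $f\in\cS_R$ have profiles in any given neighborhood of the set of persistent points.

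Write $H$ for entropy, and $H_\infty$ for minus the logarithm of the largest atom. Fix a persistent profile. Let $h$ be the minimum over all tests of $H_\infty$ divided by the dimension. Let $(a;b_1,\dots,b_k)$ have the pattern law at checks of degree $k$, and define
\[
J_k=kH(a,b_1)-H(a,b_1,\dots,b_k).
\]
Put $\kappa=k$ in the graph model and $\kappa=1$ in the matrix model.

\begin{lemma}\label{entropy}
Every persistent profile satisfies $J_k\le\kappa h$ for every check degree $k$.
\end{lemma}

\begin{proof}
We remove $D$ checks and then reattach them at random. The first step leaves at most about $e^{\kappa hD}$ candidates with the given profile. Each survives the second step with probability at most about $e^{-J_kD}$.

Suppose that $J_k>\kappa h$, and choose $\eta>0$ with $J_k-\eta>\kappa(h+3\eta)$. Take a test attaining $h$. Let $w$ be its dimension, and let $\alpha$ be an atom of mass $e^{-wh}$. Let $W$ consist of $D$ random checks of degree $k$, each with randomly ordered neighbors. We let $n\to\infty$ first and $D\to\infty$ afterwards. Whp $W$ is disjoint from $R$ and has $kD$ distinct neighbors outside $R\cup W$, which we call \emph{ports}.

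Let $\Sigma(G)$ be the group of $G$-valued functions $f_0$, supported on variables outside $W$, with $Mf_0=0$ outside $R\cup W\cup\cN(W)$. It is determined by the graph with $W$ removed. We claim that
\begin{equation}\label{dimSigma}
\dim\Sigma(\F_p)\le X_n+|R|+\kappa D .
\end{equation}
In the matrix model, only $|R|+D$ nontrivial equations have been dropped. In the graph model, $|R|+(k+1)D$ have been dropped. The resulting solution space contains the unit vectors at $W$, so requiring $f_0=0$ on $W$ lowers its dimension by exactly $D$. This proves \eqref{dimSigma}. By Lemma~\ref{small}, $\Sigma(\F_p)$ is whp eligible.

Discard from the test the members that meet $W$. Call $f_0\in\Sigma(G)$ a \emph{candidate} if it equals $\alpha$ on a fraction at least $e^{-w(h+\eta)}$ of the test, and let $U$ be the number of candidates. Draw $j=\lceil\kappa D/w\rceil$ independent members of the test, and successively restrict $\Sigma(\F_p)$ to the functions vanishing on them. By Lemma~\ref{rich} there is $d_0$, independent of $D$, with the following property whp: as long as the dimension is at least $d_0$, a draw fails to lower it by $w$ with conditional probability at most $\eta/|G|^2$. If there are $s$ such failures, the final dimension is at most $d_0+X_n+|R|+2s$. Also $E|G|^{2s}\le(1+\eta)^j$, where the expectation is over the draws.

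The elements of $\Sigma(G)$ equal to $\alpha$ on all $j$ members form either the empty set or a coset of the subgroup vanishing on them. Taking expectations over the draws gives
\[
Ue^{-w(h+\eta)j}\le|G|^{d_0+X_n+|R|}(1+\eta)^j .
\]
Since $X_n$ is tight, the event
\begin{equation}\label{U}
U\le e^{\kappa(h+3\eta)D}
\end{equation}
has probability tending to one as $n\to\infty$ and then $D\to\infty$.

Now condition on $R$, $W$ and the graph with $W$ removed. This determines the candidates, and the ports are attached to the $kD$ ordered half-edges of $W$ by a uniform bijection. If a candidate $f_0$ extends across $W$ to an element of $\cS_R$, then the edge from $W$ to a port $u$ must have label $(-(Mf_0)(u),f_0(u))$. These labels do not depend on the bijection.

For an empirical law $\nu$ of $D$ patterns, let $\bar\nu$ be the empirical law of their $kD$ labels. At most $e^{DH(\nu)}$ sequences of patterns have empirical law $\nu$. Each requires one particular arrangement of the port labels. That arrangement has probability zero or the reciprocal of a multinomial coefficient, hence at most $D^{O(1)}e^{-kDH(\bar\nu)}$. There are $D^{O(1)}$ choices of $\nu$. Choose an open neighborhood $O'$ of the given pattern law on which $kH(\bar\nu)-H(\nu)\ge J_k-\eta$. On the event \eqref{U}, the conditional probability that some candidate extends with $\nu\in O'$ is at most
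\[
D^{O(1)}\exp\bigl(\kappa(h+3\eta)D-(J_k-\eta)D\bigr),
\]
which tends to zero.

On the other hand, suppose some $f\in\cS_R$ has profile in a small enough neighborhood $O$ of the given one. Choose such an $f$ before drawing $W$. For large $n$ its restriction to $V\setminus W$ is a candidate. By the law of large numbers, its empirical pattern law on $W$ lies in $O'$ with probability tending to one as $D\to\infty$. So the probability that such an $f$ exists tends to zero, contradicting persistence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Fix a persistent profile. Its patterns are valid, and $b_1,\dots,b_k$ are exchangeable given $a$. Since $b_k$ is determined by the other entries,
\[
H(a,b_1,\dots,b_k)\le H(a)+(k-1)H(b_1\mid a).
\]
Therefore
\begin{equation}\label{chain}
J_k\ge H(a,b_1)+(k-2)H(a)\ge H_\infty(a,b_1)+(k-2)H_\infty(a)\ge\kappa h .
\end{equation}
For the last step, note that in the graph model the laws of $a$ and $(a,b_1)$ are mixtures of laws on tests of dimensions one and two. In the matrix model $a=0$, and the law of $b_1$ is a mixture of laws on tests.

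By Lemma~\ref{entropy}, equality holds throughout \eqref{chain}. Hence, given $a$, the entries $b_1,\dots,b_{k-1}$ are independent and identically distributed. Their sum is $-\lambda_ka-b_k$, so it has the same entropy as one of them. As $k-1\ge2$, the sum $b_1+b_2$ is independent of $b_2$. The conditional law of $b_1$ is thus invariant under differences of points of its support. So it is uniform on a coset $C_{k,a}$ of a subgroup, and equality in \eqref{chain} gives $|C_{k,a}|=e^h$.

In the graph model, equality also shows that $a$ is uniform on a set $S_k$ of size $e^h$. The law on the edge test $(k,k')$ is supported on $S_k\times S_{k'}$ and has $H_\infty\ge2h$, so it is uniform there. Thus $S_{k'}\subset C_{k,a}$ for all $k,k'$ and $a\in S_k$, and all these sets equal one coset $C$.

In the matrix model, consider a type of row having a neighbor of degree $k$. Its law is supported on $C_{k,0}$ and has $H_\infty\ge h$, so it is uniform on $C_{k,0}$. Any two column degrees occur together in some type. Again there is a single coset $C$.

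Write $C=a_0+G'$. Validity of the patterns gives $(k+\lambda_k)a_0\in G'$ for every check degree $k$. Suppose $f\in\cS_R$ has profile close to this one. Subtract $a_0$ from $f$ on the variables and reduce modulo $G'$. The result solves the equations outside $R$ and has support smaller than $\varepsilon_0n$, so it vanishes by Lemma~\ref{small}. If $f$ is generic, this forces $C=G$. The profile with $C=G$ has uniform valid patterns and uniform labels.
\end{proof}

\section{Moments of the limit}\label{mom}

Let $R$ consist of $D_0$ random checks of each degree, with randomly ordered neighbors, and put $D=|R|$. Let $c$ be an assignment of patterns, not necessarily valid, to the vertices of $R$. Write $Y_n(c)$ for the number of generic $f\in\cS_R$ having these patterns.

Call $c$ \emph{admissible} if every conservation law sums to zero over the labels in $c$. Assignments of valid patterns are admissible. If $Y_n(c)>0$, then $c$ is admissible: a conservation law sums to zero over all ordered adjacent pairs, and also over the pairs starting at any vertex outside $R$.

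By \eqref{SR} and Proposition~\ref{tails}, the variables $Y_n(c)$ are tight, and their subsequential limits have finite moments of all orders.

\begin{lemma}\label{switch}
Along any subsequence on which $(Y_n(c))_c$ converges in distribution to $(Y(c))_c$, the mean $EY(c)$ is the same for all admissible $c$.
\end{lemma}

\begin{proof}
A \emph{piece} is a vertex with ordered neighbors, or a directed edge (from a row to a column in the matrix model). A piece has \emph{slots}, each attached to a vertex called its \emph{port}.
\begin{itemize}
\item A vertex with pattern $(a;b_1,\dots,b_k)$ has one slot for each neighbor, with labels $(a,b_j)$.
\item An edge whose ends have values $a,b$ has one slot for each end, with labels $(b,a)$ and $(a,b)$. We call $(a,b)$ its pattern, and regard all edge patterns as valid.
\end{itemize}
In both cases, a slot's label gives the value that the port sees, followed by the value at the port. Let $\ell(u)$ be the vector counting the labels in a pattern or list of patterns $u$.

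Let $\Lambda$ be the lattice generated by the differences $\ell(u')-\ell(u)$, where $u,u'$ are valid patterns for pieces of the same kind: two edges, or two vertices of equal degree and side. An $\mathbb{R}/\Z$-valued function on labels annihilates $\Lambda$ exactly when it is a conservation law plus a constant, with one constant for each side in the matrix model. So if $c,c'$ are admissible, duality gives $\ell(c)-\ell(c')\in\Lambda$. There are therefore lists $u=(u_1,\dots,u_r)$ and $u'=(u_1',\dots,u_r')$ of valid patterns, with $u_i$ and $u_i'$ of the same kind, such that
\[
\ell(c)+\ell(u)=\ell(c')+\ell(u').
\]
Fix a permutation $\sigma$ of the slots that carries the labels of $(c,u)$ to those of $(c',u')$.

Besides $R$, mark $r$ independent random pieces of the required kinds. Let $Y_n(c,u)$ count the functions in $Y_n(c)$ that also have patterns $u$ on these pieces. Whp the marked vertices and the ports are all distinct, and the only edges between ports are the marked ones. Reattaching the ports according to $\sigma$ is a bijection of the set of marked graphs with this property. It preserves probability, since all marked graphs are equally likely.

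Given $f$ counted by $Y_n(c,u)$, change its values at the marked vertices to those prescribed by $(c',u')$. After the reattachment, every port sees the same value as before. We thus obtain a solution outside $R$ for the new graph, with patterns $(c',u')$, and this operation is reversible. By Proposition~\ref{uniform}, whp it preserves genericity in both directions, since it changes boundedly many values. Hence the laws of $Y_n(c,u)$ and $Y_n(c',u')$ differ by $o(1)$ in total variation.

Let $\theta$ be the reciprocal of the number of valid lists of these kinds. By Proposition~\ref{uniform}, for each fixed $y$,
\[
E[Y_n(c,u);\,Y_n(c)\le y]=\theta E[Y_n(c);\,Y_n(c)\le y]+o(1),
\]
and likewise for $(c',u')$. Pass to a further subsequence on which all these variables converge jointly, and then let $y\to\infty$. This gives
$\theta EY(c)=EY(c,u)=EY(c',u')=\theta EY(c')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moments}]
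Tightness is Proposition~\ref{tails}. Take a subsequence on which $Y_n\to Y$ in distribution, and for each $D_0$ refine it as in Lemma~\ref{switch}. Then $Y$ has the law of the sum of $Y(c)$ over valid $c$. Let $Y^*$ be the sum over all admissible $c$, which is the limit of the number of generic elements of $\cS_R$.

A fraction $|G|^{-D}$ of all assignments is valid. By orthogonality of characters, the admissible fraction is
\[
\frac1{|\Gamma(G)|}\sum_{\omega\in\Gamma(G)}\ \prod_{v\in R}E\exp\Bigl(2\pi i\sum_j\omega(a,b_j)\Bigr),
\]
where each expectation is over a uniform pattern at $v$. By the last assertion of Lemma~\ref{laws}, this tends to $1/|\Gamma(G)|$ as $D_0\to\infty$. Lemma~\ref{switch} now gives
\begin{equation}\label{ratio}
EY=(|\Gamma(G)|+o(1))\,|G|^{-D}EY^*\qquad(D_0\to\infty).
\end{equation}

The group $\cS_R$ is the kernel of a map $G^n\to G^{n+m-D}$. This map is onto unless some nonzero null vector of $M$ over $\F_p$, supported on checks, vanishes on $R$. There are at most $p^{X_n}$ such null vectors to consider. By Lemma~\ref{small}, each vanishes on $R$ with probability exponentially small in $D_0$. Thus $|\cS_R|=|G|^{D-m}$ with probability tending to one as $n\to\infty$ and then $D_0\to\infty$.

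If the values of $f$ lie in a given coset of a proper subgroup $G'$, then $(Mf)|_R$ lies in a given coset of $(G')^R$. So $\cS_R$ has $O(2^{-D}|G|^{D+X_n})$ nongeneric elements. It follows that $|G|^{-D}Y^*\to|G|^{-m}$ in probability. By \eqref{SR} and Proposition~\ref{tails}, its second moment is bounded uniformly in $D$. The means therefore converge, and \eqref{ratio} completes the proof.
\end{proof}

We pass from moments to distributions using a theorem of Wood (\cite[Theorem~8.3]{W1}, \cite[Theorem~3.1]{W2}). Let $\mathcal{A}$ be a random finite abelian group of exponent dividing $p^e$. If $E|\Sur(\mathcal{A},G)|\le|\wedge^2G|$ for all $G$ of exponent dividing $p^e$, then these moments determine the law of $\mathcal{A}$.

For each cokernel below, tightness of $X_n$ makes its reduction modulo $p^e$ tight, and Theorem~\ref{moments} gives the moments of every subsequential limit. Wood's theorem then identifies that limit. Taking $e=1$ gives the rank distribution, and taking $p^{e-1}G=0$ gives the limiting probability that the $p$-part is $G$.

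\section{Rectangular matrices}\label{rect}

This section proves Theorem~\ref{main}. We use the matching formula of Bordenave, Lelarge and Salez \cite{BLS}, in the following case. Suppose bipartite graphs of bounded degree converge locally to the two-type unimodular Galton--Watson tree with degree generating functions $\varphi,\psi$ of equal positive mean. Here degrees $0$, $1$ and $2$ are allowed. Then the fraction of either side left uncovered by a maximum matching tends to $\max_{[0,1]}F$, with $F$ as in \eqref{F}.

\begin{lemma}\label{hall}
If all $\lambda_k$ are zero, then \eqref{cond} implies \textup{(E)} in both models.
\end{lemma}

\begin{proof}
A null vector of the adjacency matrix of a tree vanishes at the neighbor of any leaf. So $\tau(S)$ counts the isolated vertices of $S$, and $\tau(S)-|\partial S|=|S|-|\cN(S)|$. Suppose (E) fails. Then along a subsequence, with probability bounded below, there is a set $S$ with $\varepsilon n\le|S|\le(1-\varepsilon)n$ and $|\cN(S)|\le|S|+o(n)$.

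In the graph model, pass to the bipartite double cover, with $S$ on one side and $\cN(S)$ on the other. In both models, the number of edges from $\cN(S)$ to the complement of $S$ is
\[
z=\sum_{v\in\cN(S)}\deg v-\sum_{v\in S}\deg v .
\]
Having chosen $S$, delete each vertex $v$ of the bipartite graph independently with probability $\gamma\deg v$, where $\gamma>0$ is small. Whp the survivors in $S$ outnumber those in $\cN(S)$ by at least $\gamma z-o(n)$. Every matching leaves at least this many vertices uncovered.

The remaining graph converges locally to a two-type unimodular Galton--Watson tree. Its generating functions $\varphi_\gamma,\psi_\gamma$ have a common mean $\bar d$, since both sides lose the same proportion of vertices. Their coefficients are within $O(\gamma)$ of those of $\varphi,\psi$. Their constant and linear coefficients are $O(\gamma^2)$, because all original degrees are at least three.

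Put $g_1=\varphi_\gamma'/\bar d$ and $g_2=\psi_\gamma'/\bar d$, so that $g_i(x)\le C(\gamma+x)^2$. The corresponding function $F_\gamma$ is $O(\gamma^2)$ at $0$ and at $1$, and
\begin{equation}\label{Fprime}
F_\gamma'(t)=\psi_\gamma''(1-t)\,\bigl[g_1(1-g_2(1-t))-t\bigr].
\end{equation}
For suitable constants $C',t_0>0$, the bracket is negative on $[C'\gamma^2,t_0]$ and positive on $[1-t_0,1-C'\gamma^2]$. On $[t_0,1-t_0]$ we have $F_\gamma<0$ for small $\gamma$, by \eqref{cond}. Hence $\max F_\gamma=O(\gamma^2)$. The matching formula gives $\gamma z\le O(\gamma^2n)+o(n)$. As $\gamma$ is arbitrary, we may assume $z=o(n)$.

In the matrix model, only $o(n)$ edges then leave $S\cup\cN(S)$, contrary to Lemma~\ref{standard}(b). In the graph model, only $o(n)$ edges of the original graph leave either of the sets $S\cap\cN(S)$ and $S\cup\cN(S)$. By Lemma~\ref{standard}(b), they have sizes $o(n)$ and $n-o(n)$. The graph is then within $o(n)$ edges of being bipartite, which the same lemma excludes.
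\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The elements of $\cS_\emptyset$ are the homomorphisms from $\cok B_n$ to $G$. If one of them takes its values on the rows in $a_0+G'$, then $(\gcd\psi)a_0\in G'$, and so $a_0\in G'$. Thus the generic elements are exactly the surjections. Since $p\nmid\gcd\varphi$, Lemma~\ref{laws} shows that $\Gamma(G)$ is trivial.

By Lemma~\ref{hall} and Theorem~\ref{moments}, every subsequential limit has moments $|G|^{-m}$. These are the moments of the law in \eqref{CL}, which is the limit for uniform matrices over $\Z_p$ \cite{W2}. This proves \eqref{CL} and the convergence to $\mathcal{Q}_p$.

Finally, the probability that $B_n$ has rank less than $n$ over $\mathbb{Q}$ has limit superior at most $1-\mathcal{Q}_p(0)$ for every prime $p>\Delta$. This bound tends to zero as $p\to\infty$.
\end{proof}

\begin{remark}
Suppose $\varphi''$ and $\psi''$ are log-concave on $(0,1)$, a hypothesis that appears in \cite{BLS2}. With $\gamma=0$, the function $g_1(1-g_2(1-t))$ has a log-concave derivative vanishing at both endpoints. It is therefore convex and then concave, and crosses the diagonal once in $(0,1)$. By \eqref{Fprime}, $F$ decreases and then increases, so \eqref{cond} holds.
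\end{remark}

\section{Symmetric matrices with zero diagonal}\label{sym}

Let $A_n$ be the adjacency matrix of a uniform simple graph on $n$ vertices whose prescribed degrees have limit $\varphi$. For a finite abelian $p$-group $G$, put
\[
\mu_p(G)=\frac{\#\{\text{perfect symmetric pairings }G\times G\to\mathbb{C}^*\}}{|G|\,|\Aut G|}\prod_{i\ \mathrm{odd}}(1-p^{-i}).
\]
This is the limiting cokernel law of uniform symmetric matrices over $\Z_p$, and its moments are $|\wedge^2G|$ \cite{CKLPW,W1}.

\begin{theorem}\label{graphs}
Assume \eqref{cond} with $\psi=\varphi$, and let $p\nmid\gcd\varphi$. If $p$ is odd, then $P(\cok A_n\otimes\Z_p\cong G)\to\mu_p(G)$ for every $G$, and
\[
P(n-\rank_{\F_p}A_n=j)\to\frac{\prod_{i\ \mathrm{odd}}(1-p^{-i})}{\prod_{i=1}^j(p^i-1)} .
\]
If $p=2$, then the corank has the parity of $n$, and along $n\equiv j\pmod2$,
\begin{equation}\label{alt}
P(n-\rank_{\F_2}A_n=j)\to\frac{2^j\prod_{i\ \mathrm{odd}}(1-2^{-i})}{\prod_{i=1}^j(2^i-1)} .
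\end{equation}
Moreover, $A_n$ is whp invertible over $\mathbb{Q}$.
\end{theorem}

\begin{proof}
Condition (E) holds by Lemma~\ref{hall}. As in the proof of Theorem~\ref{main}, the generic solutions are the surjections from the cokernel. In Lemma~\ref{laws}, condition \eqref{lawcond} says that $\chi=0$, so $\Gamma(G)$ is the group of antisymmetric bilinear forms. For odd $p$ it has order $|\wedge^2G|$. This proves the first two assertions, and invertibility follows on letting $p\to\infty$.

Modulo $2$ the matrix is alternating, so its rank is even. Let $X$ be a subsequential limit of the corank along $n$ of fixed parity. Since $|\Gamma(\F_2^t)|=2^{t(t+1)/2}$, we have
\[
E\prod_{i<t}(2^X-2^i)=2^{t(t+1)/2}\qquad\text{for all }t .
\]
The limit for uniform alternating matrices is \eqref{alt} \cite[Section~5]{FG}. It has the same moments, because $t$ independent vectors lie in the kernel of such a matrix with probability $2^{-nt+t(t+1)/2}$.

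These moments determine a law of given parity, as observed by Heath-Brown \cite{HB}. Indeed, expanding powers with Gaussian binomial coefficients gives $E\,2^{tX}\le4(t+1)2^{t(t+1)/2}$. For $j$ of the given parity, consider the entire function
\[
g_j(x)=\prod_{i\ge0,\ i\equiv j\ (2),\ i\ne j}(1-x/2^i).
\]
Its $t$th coefficient is $O(2^{-t(t-1)})$. So $Eg_j(2^X)=g_j(2^j)P(X=j)$ can be computed term by term from the moments.
\end{proof}

\section{Laplacian matrices}\label{lap}

Now take $\lambda_k=-k$ in the graph model, so that $-M$ is the Laplacian. The sandpile group is the quotient of the integer vectors of sum zero by $M\Z^V$. For large primes, no condition on $\varphi$ is needed.

\begin{theorem}\label{sandpile}
Let the prescribed degrees have any limit $\varphi$ supported on $\{3,\dots,\Delta\}$, and let $p>\Delta^{\Delta-2}$. For every finite abelian $p$-group $G$, the probability that the Sylow $p$-subgroup of the sandpile group is isomorphic to $G$ tends to $\mu_p(G)$.
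\end{theorem}

\begin{proof}
Let $K$ be a tree counted by $\tau(S)$. At least $3|K|-2(|K|-1)=|K|+2$ edges leave $K$. So $-M_K$ is positive definite, and its determinant is at most $\Delta^{|K|}$ by Hadamard's inequality. The determinant is divisible by $p$, so $|K|\ge\Delta-1$. Each such tree therefore sends at least $\Delta+1$ edges to $\partial S$, and
\[
(\Delta+1)\tau(S)\le\Delta|\partial S|.
\]
Together with Lemma~\ref{standard}(b), this gives (E).

The graph is whp connected, by Lemma~\ref{standard}. Homomorphisms from the sandpile group to $G$ are the elements of $\cS_\emptyset$ modulo constants, and the surjections correspond to the generic elements. As $p$ is odd, \eqref{lawcond} holds for all $\beta$ and $\chi$. Thus $|\Gamma(G)|=|G|\,|\wedge^2G|$. By Theorem~\ref{moments}, every subsequential limit has moments $|\wedge^2G|$.
\end{proof}

\section{Arbitrary degrees and arbitrary fields}\label{all}

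Consider a configuration model, bipartite or not, with any degree sequence and $N\ge2$ half-edges. Let $\mathbb{K}$ be any field. For each ordered pair of half-edges fix a nonzero weight $w(x,y)\in\mathbb{K}$. Let $A_{uv}$ be the sum of $w(x,y)$ over matched pairs with $x$ at $u$ and $y$ at $v$. Let $\nu$ be the size of a maximum matching in the bipartite double cover of the multigraph. Clearly $\rank A\le\nu$.

\begin{theorem}\label{sqrt}
For every degree sequence, field and choice of weights,
\[
E(\nu-\rank A)\le4\sqrt N+4 .
\]
\end{theorem}

In particular, in the graph model with any limit $\varphi$, the rank over every field is whp $(1-\max F+o(1))n$. The proof compares $A$ with a generic matrix one edge at a time. It uses the pinning idea of \cite{Mo}, which was applied to ranks in \cite{CEGHR}.

Order and direct the edges uniformly at random, as $(x_i,y_i)$ for $1\le i\le N/2$. Define $A(t)$ by multiplying $w(x_i,y_i)$ by an indeterminate $t_i$, and $w(y_i,x_i)$ by $t_i^{-1}$.

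\begin{lemma}\label{generic}
The matrix $A(t)$ has rank $\nu$ over $\mathbb{K}(t)$.
\end{lemma}

\begin{proof}
A maximum matching of the double cover is a family of disjoint directed paths and cycles in the multigraph. Replace each path by its alternate edges, traversed in both directions. This does not decrease the size, so some set of $\nu$ vertices has a cover by directed cycles.

Expand the principal minor on this set as a sum over such covers. The monomial of a cover records the edges that it traverses in only one direction. Choose a cover with as many of these edges as possible. Another cover with the same monomial would give a second perfect matching of the vertices on the remaining edges. The two matchings would contain an alternating cycle, and traversing that cycle in one direction would contradict maximality. So the chosen monomial has a nonzero coefficient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sqrt}]
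Work over $\mathbb{K}(t)$. Introduce an unknown $f(v)$ for each vertex and an unknown $g_x$ for each half-edge, subject to $\sum_{x\text{ at }v}g_x=0$ for each $v$. For $x$ at $v$, put $z_x=(f(v),g_x)$. The kernel of $A(t)$ is obtained by imposing, for each edge, the two equations
\begin{equation}\label{glue}
z_{x_i}=t_iL_iz_{y_i},\qquad\text{where }L_i(a,b)=\bigl(b/w(y_i,x_i),\ w(x_i,y_i)a\bigr).
\end{equation}

Let $\ell=\lceil\sqrt N/2\rceil$, and choose $\theta$ uniformly from $\{0,\dots,\ell-1\}$. Omit \eqref{glue} for $i\le\ell$, and impose instead $z_{x_1}=\dots=z_{x_\theta}=0$. This changes the dimension of the solution space by at most $2\ell$. Now set $t_i=1$ for $i=\ell+1,\dots,N/2$ in turn.

At step $i$, consider the solution space with the equations of edge $i$ also omitted. Let $I$ be its image under $(z_{x_i},z_{y_i})$, with projections $I_x$ and $I_y$. Let $s$ be the codimension of $I$ in $I_x\oplus I_y$. On $I_x\oplus I_y$, the equations \eqref{glue} have rank $\dim(I_x+L_iI_y)$ for every nonzero value of $t_i$. So setting $t_i=1$ changes the dimension of the solution space by at most $s$.

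Let $r(j)=E(\dim I_y\mid\theta=j)$, defined in the same way for $j=\ell$. Then $0\le r(j)\le2$. The number $s$ is the decrease in $\dim I_y$ caused by also imposing $z_{x_i}=0$. Given the edges whose equations are in force, and given $y_i$, the half-edges $x_1,\dots,x_\ell,x_i$ are exchangeable. Therefore
\[
Es=\frac1\ell\sum_{j=0}^{\ell-1}\bigl(r(j)-r(j+1)\bigr)\le\frac2\ell .
\]
Sum over $i$, and account for the first $\ell$ edges at both ends of the comparison. With Lemma~\ref{generic}, this gives
\[
E(\nu-\rank A)\le\frac N\ell+4\ell\le4\sqrt N+4.\qedhere
\]
\end{proof}

\end{document}
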